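# Optimal bounds for two-phase surface tensions and nonlinear composites, and a proof of Gurson's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider mixtures, in prescribed proportion, of two isotropic materials with energies α|E|^p and β|E|^p, where 1 ≤ p < 2. In every dimension we find the optimal joint upper bounds for the values of the homogenized energy on an orthonormal frame. These are nonlinear counterparts of the Murat–Tartar and Lurie–Cherkaev bounds. For p = 1 we obtain the exact set of values that homogenized two-phase surface tensions, and stable norms of two-phase metrics, can take on a frame. The same method proves Idiart's conjecture that Gurson's formula bounds the hydrostatic strength of a porous plastic solid. It also proves that the whole Gurson criterion is an outer bound for every macroscopically isotropic porous solid. The main tool is an obstacle problem, which surrounds an arbitrary measurable phase by shells that can be compared with the layers of a laminate.

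## 1. Introduction

### 1.1 Previous results

**Surface tensions.** Braides [1] characterized the homogenized surface tensions φ of planar Ising systems with bonds α < β. If f is the proportion of α-bonds, the only constraints on the norm φ are the trivial ones and

$$\tfrac12\big(\varphi(e_1)+\varphi(e_2)\big)\le f\alpha+(1-f)\beta. \tag{1}$$

Braides and Kreutz [2] extended this to all dimensions and all finite interaction ranges.

Both papers point to the unsolved continuum problem, in which a coefficient a(x) ∈ {α, β} weights perimeter or length. Davini and Ponsiglione [3] studied it for lengths. They proved α|ξ| ≤ φ(ξ) ≤ (fα + (1−f)β)|ξ| and left the optimal bounds open.

**Nonlinear composites.** The continuum problem is the case p = 1 of the bounding problem for power-law composites. For p = 2 the optimal bounds are due to Hashin and Shtrikman, Murat and Tartar, and Lurie and Cherkaev; see [4].

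For p ≠ 2 the standard bounds are the linear comparison bounds of Talbot and Willis [5] and Ponte Castañeda [6]. Peigney and Peigney [7] improved them for isotropic planar composites. On the side of constructions, high-rank and infinite-rank laminates were computed by deBotton and Hariton [8] and by Idiart [9]. To my knowledge, no bound matching these laminates was known.

**Porous solids.** Gurson [10] derived his yield criterion from a single hollow sphere. At porosity f and matrix yield stress σ_Y, it predicts the hydrostatic strength (2/3)σ_Y log(1/f). For general isotropic microstructures, the linear comparison bound [6, 11] gives (2/3)σ_Y(1−f)/√f. This is larger by an unbounded factor as f → 0.

Idiart [12] conjectured that Gurson's value, and its viscoplastic extension, are upper bounds for every isotropic distribution of pores.

### 1.2 Setting

Let d ≥ 2, 0 < α < β and 1 ≤ p < 2. Let 𝕋 = ℝ^d/ℤ^d. We treat two cases together. In each, n denotes a unit vector and k = dim V_n.

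- **(S)** 𝓔 ⊂ L²(𝕋; ℝ^d) is the space of gradients, V_n = ℝn, and k = 1.
- **(L)** 𝓔 is the space of mean-zero divergence-free fields, V_n = n^⊥, and k = d−1.

The orthogonal projection Γ onto 𝓔 acts on a nonzero Fourier mode of direction n as the projection onto V_n.

For a measurable set A ⊂ 𝕋, put a = α on A and a = β elsewhere. Define

$$\Phi_A(\xi)=\inf_{E\in\xi+\mathcal E}\int_{\mathbb T}a\,|E|^p .$$

This function is convex, even and p-homogeneous, and it lies between α|ξ|^p and β|ξ|^p.

For p = 1, case (S) is the cell formula for the homogenized surface tension [13]. Case (L) gives the stable norm of the metric a|dx|: its dual ball consists of the means of the periodic gradient fields with |∇u| ≤ a almost everywhere.

Let 𝒢 be the closure of the set of pairs (|A|, Φ_A) under locally uniform convergence. It is compact. The *G-closure* at fraction f is 𝒢(f) = {Φ : (f, Φ) ∈ 𝒢}. In the theorems, 0 < f < 1.

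### 1.3 Results

For 0 < c < β and 0 ≤ y ≤ 1, set

$$K(c,y)=\inf_{r\in\mathbb R}\Big\{\beta(1-y+yr^2)^{p/2}-c+pcy(1-r)\Big\}.$$

For p = 1 this is

$$K(c,y)=\sqrt{(1-y)(\beta^2-yc^2)}-c(1-y).$$

A *control* is a measurable map y from [f, 1] to

$$\mathcal Y=\{z\in[0,1]^d: z_1+\dots+z_d=k\}.$$

Throughout, a dot denotes v d/dv. Let c^y be the solution of

$$\dot c_i=K(c_i,y_i(v)),\qquad c_i(f)=\alpha,\qquad i=1,\dots,d. \tag{2}$$

**Theorem 1 (optimal bounds).** Let e_1, …, e_d be any orthonormal basis.

(a) For every Φ ∈ 𝒢(f) there is a control y with Φ(e_i) ≤ c_i^y(1) for all i.

(b) For every control y there is Φ ∈ 𝒢(f), a limit of sequential laminates, with Φ(ξ) ≥ c_i^y(1)|ξ·e_i|^p for all ξ and all i.

(c) The maximum of d⁻¹ΣΦ(e_i) over 𝒢(f) is the common terminal value c_* of (2) for the constant control y_i = k/d.

**Theorem 2 (surface tensions and metrics).** Let p = 1. Then

$$\{(\varphi(e_1),\dots,\varphi(e_d)):\varphi\in\mathcal G(f)\}=\bigcup_{y}\ \prod_{i=1}^d\,[\alpha,\,c_i^y(1)].$$

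The sharp continuum form of (1) is d⁻¹Σφ(e_i) ≤ c_*, where c_* ∈ (α, β) is determined by

$$\Theta(c_*/\beta)=f\,\Theta(\alpha/\beta),$$

$$\Theta(u)=\Big(\sqrt{d-ku^2}-u\sqrt{d-k}\Big)\exp\Big(-\sqrt{\tfrac{k}{d-k}}\,\arcsin\big(u\sqrt{k/d}\big)\Big).$$

For example, take d = 2 and let α → 0. The linear comparison bound for c_*/β is (1−f)/√(1+f) = 1 − 1.5f + O(f²). The exact value is 1 − (e^{π/4}/√2)f + O(f²), and e^{π/4}/√2 ≈ 1.55.

For the third theorem, let H: [0, ∞) → [0, ∞) be continuous, concave and nondecreasing. An incompressible solid with pore set A has effective dissipation

$$\Pi_A(D)=\inf\Big\{\int_{\mathbb T\setminus A}H(|\varepsilon|^2):\ \varepsilon=D+\operatorname{sym}\nabla U,\ U\in H^1(\mathbb T;\mathbb R^d),\ \operatorname{tr}\varepsilon=0\text{ off }A\Big\}.$$

Here D is a symmetric matrix. We write D_0 for its traceless part. This setting includes perfect plasticity and power-law viscoplasticity.

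**Theorem 3 (Gurson's bound).** Let Π be a pointwise limit of functions Π_{A_j} with |A_j| → f. The inequality

$$\Pi(D)\le\int_f^1H\Big(|D_0|^2+\frac{d-1}{d}\,\frac{(\operatorname{tr}D)^2}{v^2}\Big)dv \tag{3}$$

holds whenever D_0 = 0. It holds for all D if Π is isotropic, or merely has cubic symmetry.

In particular, take d = 3 and the von Mises dissipation H(t) = σ_Y√(2t/3). Let Σ be an admissible stress, meaning that Σ:D ≤ Π(D) for all D. Put Σ_m = tr Σ/3 and Σ_eq = √(3/2)|Σ_0|. Then, with no symmetry assumption,

$$|\Sigma_m|\le\tfrac23\sigma_Y\log(1/f).$$

Under the symmetry assumption, Σ satisfies Gurson's criterion

$$\Big(\frac{\Sigma_{\rm eq}}{\sigma_Y}\Big)^2+2f\cosh\frac{3\Sigma_m}{2\sigma_Y}\le1+f^2. \tag{4}$$

This proves Idiart's conjecture, including the viscoplastic case, and removes its isotropy hypothesis. The hydrostatic bound is sharp, because hollow sphere assemblages attain it [10, 12].

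**Scope.** Theorem 2 gives all constraints that involve the values on one frame. In the lattice model these determine the whole G-closure. I do not claim this in the continuum, and the largest isotropic element of 𝒢(f) is not determined here. Also, (4) is not sharp in pure shear, where the bound of [6, 11] is better.

**Method.** The upper bounds use a partial balayage [14] of the weak phase. The idea of combining an obstacle problem with an exact L² identity appears in the weak-type estimate of Ouyang, Spector and Stockdale [15]. Obstacle problems were used to construct optimal linear microstructures in [16]. Bounding the energy by quadratic ones is the idea of [6]. The new step is to let the quadratic modulus vary along nested balayages of the given microstructure.

## 2. The obstacle problem and Gurson's bound

**Lemma 4.** Let A ⊂ 𝕋 be measurable, with 0 < |A| = f < v ≤ 1. There are a set Ω ⊃ A with |Ω| = v and a function u ∈ H²(𝕋) such that

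$$-\Delta u=\frac{1_A}{f}-\frac{1_\Omega}{v},\qquad \nabla^2u=0\ \text{ a.e. off }\Omega.$$

*Proof.* If v = 1, take Ω = 𝕋 and solve Poisson's equation.

Otherwise put b = 1/v − 1_A/f, and minimize ∫(½|∇u|² + bu) over u ≥ 0 in H¹(𝕋). The functional is coercive on this cone because ∫b > 0.

Since b is bounded, standard regularity for the obstacle problem [17, Ch. IV] gives u ∈ W^{2,q} for all q < ∞. Moreover Δu ≤ b almost everywhere, with equality in Ω = {u > 0}.

The Hessian vanishes almost everywhere on {u = 0}, so b ≥ 0 there. As b < 0 on A, we have A ⊂ Ω up to a null set. Thus Δu = b1_Ω, which is the stated equation. Integrating it gives |Ω| = v. ∎

For a set B of positive measure, let S_B be the traceless part of ∇²Δ⁻¹(1_B/|B| − 1). Put γ = (d−1)/d.

**Lemma 5.** If |A| = f and h is continuous, concave and nondecreasing on [0, ∞), then

$$\int_{\mathbb T\setminus A}h(|S_A|^2)\le\int_f^1h(\gamma/v^2)\,dv .$$

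For d = 2 and h(t) = √t, this is a periodic version of an inequality of Eremenko and Hamilton [18].

*Proof.* For v ∈ [f, 1], take Ω from Lemma 4, with Ω = A if v = f. Then S_A = S_Ω off Ω. Plancherel's theorem gives

$$\int_{\mathbb T\setminus\Omega}|S_A|^2\le\int_{\mathbb T}|S_\Omega|^2=\gamma(1/v-1).$$

Taking v = f proves the claim for h(t) = t.

For h(t) = min(t, τ), let v be the point of [f, 1] nearest to √(γ/τ). Then

$$\int_{\mathbb T\setminus A}\min(|S_A|^2,\tau)\le\tau(v-f)+\gamma(1/v-1)=\int_f^1\min(\gamma/t^2,\tau)\,dt.$$

A general h is a constant plus a nonnegative superposition of these functions. ∎

*Proof of Theorem 3.* For a pore set A, use the strain

$$\varepsilon=D+(\operatorname{tr}D)\,\nabla^2\Delta^{-1}(1_A/|A|-1).$$

Off A it is traceless and equals D_0 + (tr D)S_A.

Replace D by OᵀDO and average over the symmetry group of the cube. The matrices OᵀD_0O have average zero. By concavity of H,

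$$\operatorname{avg}_O\Pi_A(O^TDO)\le\int_{\mathbb T\setminus A}H\big(|D_0|^2+(\operatorname{tr}D)^2|S_A|^2\big).$$

Apply Lemma 5 with A = A_j and let j → ∞. The left side tends to Π(D) if D_0 = 0 or if Π has cubic symmetry. This proves (3).

In the von Mises case, D = ±I gives the hydrostatic bound. For (4), put P = Σ_eq/σ_Y and Q = 3|Σ_m|/(2σ_Y). Test with D_0 parallel to Σ_0, with |D_0|² = 3/2 and tr D = ±3b/2, where b ≥ 0. Then (3) gives

$$P+bQ\le\int_f^1\sqrt{1+b^2/v^2}\,dv=P_b+bQ_b,$$

where

$$P_b=\sqrt{1+b^2}-\sqrt{f^2+b^2},\qquad Q_b=\operatorname{arsinh}(b/f)-\operatorname{arsinh}b.$$

The addition formula for cosh gives P_b² + 2f cosh Q_b = 1 + f². As b varies, Q_b covers [0, log(1/f)).

If Q < log(1/f), choose b with Q_b = Q. Then P ≤ P_b, which is (4). If Q = log(1/f), apply this to tΣ and let t ↑ 1. ∎

## 3. From an arbitrary microstructure to a control

For b, σ > 0 put

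$$B(b,\sigma)=\sup_{Z\ge0}\big(bZ^{p/2}-\tfrac p2\sigma Z\big).$$

This function is finite and continuous. By definition,

$$bZ^{p/2}\le\tfrac p2\sigma Z+B(b,\sigma),\quad\text{with equality if }\sigma=bZ^{p/2-1}. \tag{5}$$

*Test data* consist of:

- a continuous function g on [f, 1];
- a positive nondecreasing Lipschitz function σ on [f, 1];
- a number σ_0 with 0 < σ_0 ≤ σ(f).

Let μ be the nonnegative measure on [f, 1] given by dσ plus an atom of mass σ(f) − σ_0 at f. For measurable η: [f, 1] → [0, 1], define

$$m_\eta(v)=1+\int_v^1g(t)\eta(t)\frac{dt}{t^2}$$

and

$$J[\eta]=fB(\alpha,\sigma_0)+\int_f^1B(\beta,\sigma)\,dv+\frac p2\Big\{\sigma(1)+\int_f^1\sigma g^2\eta\,\frac{dv}{v^2}-\int v\,m_\eta^2\,d\mu\Big\}.$$

**Proposition 6.** For every Φ ∈ 𝒢(f) there is a control η such that Φ(e_i) ≤ J[η_i] for every i and all test data.

*Proof.*

**Step 1: orthogonal fields.** Fix a set A with 0 < |A| < 1 and the uniform partition |A| = v_0 < … < v_L = 1. Iterating Lemma 4 gives sets

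$$A=\Omega_0\subset\Omega_1\subset\dots\subset\Omega_L=\mathbb T,\qquad|\Omega_j|=v_j,$$

and functions u_j with ∇²u_j = 0 off Ω_j and

$$-\Delta u_j=X_j:=\frac{1_{\Omega_{j-1}}}{v_{j-1}}-\frac{1_{\Omega_j}}{v_j}.$$

Put δ_j = ‖X_j‖₂² = 1/v_{j−1} − 1/v_j.

For a unit vector e, let F_j = Γ(X_j e). This equals −∇²u_j e in case (S) and X_j e + ∇²u_j e in case (L). In both cases F_j has mean zero and vanishes off Ω_j.

If j < l, then X_l is constant on Ω_j. Therefore

$$\langle F_j,F_l\rangle=\langle F_j,X_le\rangle=0 .$$

Write ‖F_j‖₂² = δ_j y_j(e). The symbol of Γ is a projection of rank k, so (y_j(e_1), …, y_j(e_d)) ∈ 𝒴.

**Step 2: the energy in each Ω_l.** Given numbers g_j, put

$$E=e+\sum_{j=1}^Lg_jF_j,\qquad m_l=1+\sum_{j>l}g_j\delta_jy_j.$$

Split E = E′ + E″, where E′ = Σ_{j≤l} g_jF_j. The field E′ vanishes off Ω_l and is orthogonal to E″.

We have 1_{Ω_l}/v_l = 1 + Σ_{j>l} X_j. By Step 1, the mean of e·E″ over Ω_l is therefore m_l. Jensen's inequality gives

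$$\int_{\Omega_l}|E|^2\ge\sum_{j\le l}g_j^2\delta_jy_j+v_lm_l^2, \tag{6}$$

and equality holds for l = L.

**Step 3: summation.** Let 0 < σ_0 ≤ … ≤ σ_L, and put

$$\hat\sigma=\sigma_L-\sum_{l=0}^{L-1}(\sigma_{l+1}-\sigma_l)1_{\Omega_l}.$$

This function equals σ_0 on A and σ_j on Ω_j∖Ω_{j−1}. By (6),

$$\int\hat\sigma|E|^2\le\sigma_L+\sum_{j=1}^L\sigma_jg_j^2\delta_jy_j-\sum_{l=0}^{L-1}(\sigma_{l+1}-\sigma_l)v_lm_l^2. \tag{7}$$

By (5),

$$\Phi_A(e)\le|A|B(\alpha,\sigma_0)+\sum_{j=1}^L(v_j-v_{j-1})B(\beta,\sigma_j)+\frac p2\int\hat\sigma|E|^2. \tag{8}$$

**Step 4: the limit.** Choose sets A_L with (|A_L|, Φ_{A_L}) → (f, Φ), and apply the construction to A_L with L shells.

Put t_j = f + j(1−f)/L. Let η^L be the control equal to (y_j(e_i))_i on (t_{j−1}, t_j]. A subsequence converges weakly-* to a control η, which does not depend on any test data.

Given test data, take g_j = g(t_j) and σ_j = σ(t_j) for j ≥ 1. Uniformly in j,

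$$v_j-t_j\to0,\qquad\delta_j=(1+o(1))\int_{t_{j-1}}^{t_j}v^{-2}\,dv.$$

Hence, for e = e_i, we have max_l |m_l − m_{η_i}(t_l)| → 0. The measures with masses σ_{l+1} − σ_l at the points t_l converge weakly to μ. Passing to the limit in (7) and (8) gives the claim. ∎

## 4. The upper bounds

Proposition 6 allows only nondecreasing σ. For a general control, the modulus σ that would make (5) exact need not be monotone. We show that it is monotone for extremal controls, and that these suffice.

### 4.1 The function K

Put κ = 2/(2−p) ≥ 2. Suppose first that (p, y) ≠ (1, 1). The equation

$$(1-y)s^\kappa+yc^2s^{\kappa-2}=\beta^\kappa$$

has a unique positive root s = s(c, y). Indeed, its left side is strictly increasing and unbounded in s, and is at most β^κ at s = β. Thus s ≥ β. By the implicit function theorem, s is smooth and ∂s/∂y > 0.

Set

$$r=c/s\in(0,1),\qquad\omega=1-y+yr^2 .$$

Then s = βω^{p/2−1}. So r is a critical point, and hence a minimizer, of the convex expression defining K. It follows that

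$$K=s\omega-c+pcy(1-r),\qquad K_c=-1+py(1-r),\qquad K_y=-\frac p2\,\frac{(s-c)^2}{s}. \tag{9}$$

In particular K_yy < 0. When p = 1, the functions K and K_c extend continuously to y = 1, and K_y → −∞ as y → 1, locally uniformly in c.

We also have 0 ≤ K ≤ β − c. For the upper bound, take r = 1 in the definition. For the lower bound, use β ≥ c and, for any real r,

$$(1-y+yr^2)^{p/2}\ge|1-y(1-r)|^p\ge1-py(1-r).$$

Thus (2) has a unique solution, and it stays in the interval [α, fα + (1−f)β].

**Lemma 7.** Every sequence of controls y^j has a subsequence along which lim c_i^{y^j}(1) ≤ c_i^y(1) for some control y and all i.

*Proof.* Pass to a subsequence with y^j → y weakly-* and c^{y^j} → c uniformly. Concavity of K in y gives ċ_i ≤ K(c_i, y_i). Gronwall's inequality then gives c_i ≤ c_i^y. ∎

### 4.2 Extremal controls

Given a control y and weights w_i > 0, let c = c^y and solve

$$\dot\lambda_i=-K_c(c_i,y_i)\lambda_i,\qquad\lambda_i(1)=w_i .$$

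Call y *extremal for w* if, for almost every v, the point y(v) maximizes Σλ_i(v)K(c_i(v), z_i) over z ∈ 𝒴.

**Proposition 8.** If y is extremal for w, then every Φ ∈ 𝒢(f) satisfies

$$\sum_iw_i\Phi(e_i)\le\sum_iw_ic_i^y(1).$$

*Proof.*

**Step 1: y is Lipschitz.** The functions c_i and λ_i are Lipschitz, and the λ_i are bounded away from zero.

If p = 1, the maximizer satisfies y_i ≤ 1 − ε for a fixed ε > 0. Indeed, some y_j is at most k/d. If y_i were close to 1, moving mass from y_i to y_j would increase the objective, because K_y → −∞ at 1.

So for every p the maximizer lies in a fixed compact convex set on which the objective is uniformly strongly concave, with gradient Lipschitz in v. The maximizer is therefore Lipschitz in v. We take this representative of y.

**Step 2: identities.** Fix i and omit it from the notation. Along the trajectory, define m by

$$\dot m=-y(1-r)m,\qquad m(1)=1,$$

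and set

$$R=rm,\qquad Z=\omega m^2=(1-y)m^2+yR^2,$$

$$\sigma=sm^{p-2}=\beta Z^{p/2-1},\qquad q=v\sigma(m-R)>0.$$

All these functions are Lipschitz.

We claim that (vσR)˙ = σ(vm)˙. Indeed, σR = cm^{p−1}, and by (9) both sides equal vm^{p−1}(s(1−y) + cy). This identity gives

$$\dot q=vm\dot\sigma,\qquad\dot R=(1-y)(m-R)-R\,\dot\sigma/\sigma. \tag{10}$$

Differentiate Z = (1−y)m² + yR², and use Ż = −κZσ̇/σ. The result is

$$(\kappa Z-2yR^2)\,\frac{\dot\sigma}{\sigma}=\dot y\,(m^2-R^2)+2y(1-y)(m-R)^2. \tag{11}$$

The coefficient on the left equals κ(1−y)m² + (κ−2)yR², which is positive.

By (9), λ = wvm^p. Put

$$\rho=wq^2/\sigma=-\tfrac2p\,v\lambda K_y.$$

By (10),

$$\frac{\dot\rho}{\rho}=\frac{1+r}{1-r}\,\frac{\dot\sigma}{\sigma}. \tag{12}$$

Restoring the indices, extremality gives

$$\sum_i\rho_i(z_i-y_i)\ge0\qquad\text{for all }z\in\mathcal Y. \tag{13}$$

**Step 3: every σ_i is nondecreasing.** Suppose that σ̇_i < 0 at an interior point where y is differentiable. By (11), ẏ_i < 0. Since Σy_j is constant, ẏ_j > 0 for some j. By (11) again, σ̇_j > 0.

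Both y_i and y_j have nonzero derivative, so both lie in (0, 1) near this point. There (13) forces ρ_i = ρ_j. But (12) gives ρ̇_i < 0 < ρ̇_j, a contradiction.

**Step 4: the test data are exact at y.** Omit i again. Take σ as above, together with

$$g=q/\sigma=v(m-R),\qquad\sigma_0=\alpha m(f)^{p-2}=r(f)\sigma(f).$$

By Step 3 these are test data, and m_y = m. We have q(f) = f m(f)(σ(f) − σ_0), so (10) gives

$$q(v)=\int_{[f,v]}t\,m(t)\,d\mu(t). \tag{14}$$

A direct computation gives d(vm²)/dv + g²y/v² = Z. After integration by parts, the expression in braces in J[y] is therefore

$$\sigma_0fm(f)^2+\int_f^1\sigma Z\,dv.$$

Equality holds in (5) for both phases. Hence

$$J[y]=f\alpha\,m(f)^p+\int_f^1\beta Z^{p/2}\,dv=c(1).$$

The last equality holds because d(vcm^p)/dv = sωm^p = βZ^{p/2}, by (9).

**Step 5: comparison.** For any η: [f, 1] → [0, 1], we have m_η² ≥ m² + 2m(m_η − m). Insert this in J, and use μ ≥ 0, Fubini's theorem and (14):

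$$J[\eta]\le J[y]+\frac p2\int_f^1(\sigma g^2-2gq)(\eta-y)\frac{dv}{v^2}=c(1)-\frac p2\int_f^1\frac{q^2}{\sigma}(\eta-y)\frac{dv}{v^2}.$$

Apply this to each component of the control η from Proposition 6. Multiplying by w_i and summing gives

$$\sum_iw_i\Phi(e_i)\le\sum_iw_ic_i(1)-\frac p2\int_f^1\sum_i\rho_i(\eta_i-y_i)\frac{dv}{v^2}.$$

The integrand is nonnegative by (13). ∎

### 4.3 Proof of Theorem 1(a) and of the inequality in (c)

Fix Φ ∈ 𝒢(f) and M > 0. Write b_i = c_i^y(1) − Φ(e_i). By Lemma 7, some control y minimizes Σ exp(−Mb_i).

We use Pontryagin's maximum principle with free endpoint [19, Ch. 4]. It applies because the control set is compact, K and K_c are continuous, and the terminal cost is smooth. It states that a minimizer is extremal for weights equal to minus the gradient of the terminal cost. Here these weights are w_i = M exp(−Mb_i) > 0.

Proposition 8 now gives

$$\sum_i b_ie^{-Mb_i}\ge0.$$

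Each term is at most 1/M. If b_i < 0, the i-th term is at most b_i. Hence b_i ≥ −d/M for every i. Letting M → ∞ and applying Lemma 7 proves (a).

For the constant control y_i = k/d with equal weights, all the c_i coincide, and so do all the λ_i. By concavity this control is extremal. Proposition 8 gives ΣΦ(e_i) ≤ dc_*. ∎

## 5. Attainment

### 5.1 Lamination

The next lemma is the usual lamination formula. We include a proof that covers p = 1.

**Lemma 9.** Let (f_l, Φ_l) ∈ 𝒢 for l = 1, 2. Let n be a unit vector, and let ϑ_1, ϑ_2 > 0 have sum 1. Then 𝒢(ϑ_1f_1 + ϑ_2f_2) contains

$$\Phi(\xi)=\min\big\{\vartheta_1\Phi_1(\xi_1)+\vartheta_2\Phi_2(\xi_2):\ \vartheta_1\xi_1+\vartheta_2\xi_2=\xi,\ \xi_1-\xi_2\in V_n\big\}.$$

*Proof.* By coercivity, the formula is continuous in its data. So we may assume that f_l = |A_l|, that Φ_l = Φ_{A_l}, and that n is a rational direction.

Divide 𝕋 into periodic layers U_1 and U_2 normal to n, with volumes ϑ_1 and ϑ_2. Choose smooth cutoffs 0 ≤ χ_l ≤ 1, supported in U_l and equal to 1 on U_l except on a set of measure at most ε. For integers N define

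$$A^N=\bigcup_{l}\{x:\chi_l(x)=1,\ Nx\in A_l\}.$$

As N → ∞ and then ε → 0, the volume of A^N tends to ϑ_1f_1 + ϑ_2f_2. We show that Φ_{A^N} tends to Φ in the same limit.

*A cutoff fact.* Let F ∈ L^q, with 2 ≤ q ≤ ∞, be a mean-zero gradient or a mean-zero divergence-free field. Then χ_lF(N·) is within O(1/N) in L^q of a field of the same kind.

To see this, write F = ∇u, or F = div M with M antisymmetric. The potentials can be taken in L^q, because the gradient of the periodic Green function is integrable. Now use N⁻¹∇(χ_l u(N·)) or N⁻¹div(χ_l M(N·)).

*Upper bound.* Fix ξ and minimizers ξ_l in the formula. Choose nearly optimal correctors E_l ∈ 𝓔 for Φ_l(ξ_l). The field equal to ξ_l on U_l belongs to ξ + 𝓔. So the field equal to ξ_l + χ_lE_l(N·) on U_l is within O(1/N) of ξ + 𝓔 in L². Periodic averaging gives limsup Φ_{A^N}(ξ) ≤ Φ(ξ) in the iterated limit.

*Lower bound.* By minimality there are subgradients t_l ∈ ∂Φ_l(ξ_l) with t_1 − t_2 ⊥ V_n. Let W_A^*(x, ·) be the convex conjugate of a(x)|·|^p. Fenchel duality gives fields τ_l ∈ 𝓔^⊥ ∩ L^{p′}, with mean t_l, such that

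$$\int W_{A_l}^*(x,\tau_l)=\Phi_l^*(t_l).$$

Define τ^N = t_l + χ_l(τ_l(N·) − t_l) on U_l. In L^{p′}, this field is within O(1/N) of a field in 𝓔^⊥ with mean t = ϑ_1t_1 + ϑ_2t_2.

Where χ_l < 1 in U_l, the coefficient is β. The conjugate of β|·|^p lies below both W_{A_l}^* and Φ_l^*. By convexity, on U_l,

$$W_{A^N}^*(x,\tau^N)\le\chi_l\,W_{A_l}^*(Nx,\tau_l(Nx))+(1-\chi_l)\,\Phi_l^*(t_l).$$

For p > 1, the O(1/N) correction changes the dual energy by o(1). For p = 1, the dual energy is the constraint |τ| ≤ a. Since α > 0, this constraint is restored by dividing the corrected field by 1 + O(1/N).

In both cases, weak duality gives

$$\liminf_N\Phi_{A^N}(\xi)\ge t\cdot\xi-\sum_l\vartheta_l\Phi_l^*(t_l)=\sum_l\vartheta_l\Phi_l(\xi_l)=\Phi(\xi).\qquad∎$$

The formula of Lemma 9 immediately gives the following rule.

**(R)** If Φ_1 and Φ_2 have affine minorants whose slopes differ by a vector orthogonal to V_n, then the ϑ-weighted average of these minorants is a minorant of Φ.

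### 5.2 Proof of Theorem 1(b) and (c)

We add thin layers of the phase β repeatedly, as in [8, 9]. The solution of (2) depends continuously on the control in L¹, and 𝒢 is compact. So we may assume that y is piecewise constant, with all y_i < 1.

**One step.** Suppose that (f′, Φ) ∈ 𝒢 and that Φ(ξ) ≥ c_i|ξ·e_i|^p for all i. Let y be one of the finitely many values of the control. List the 2^d unit vectors n_j given by all choices of signs in

$$\sum_i\pm\sqrt{y_i}\;e_i\quad\text{in case (S)},\qquad\sum_i\pm\sqrt{1-y_i}\;e_i\quad\text{in case (L)}.$$

Let Q_j be the orthogonal projection onto the orthogonal complement of V_{n_j}. Then |Q_je_i|² = 1 − y_i, and the average of Q_je_i over j is (1 − y_i)e_i.

Let h > 0 be small. Laminate Φ successively with β|·|^p in the directions n_j, each time with fraction ϑ = 2^{−d}h of the phase β. Call the result Φ⁺. Its fraction of the phase α is f′(1 − h + O(h²)). We claim that

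$$\Phi^+(\xi)\ge\big(c_i+hK(c_i,y_i)-Ch^{3/2}\big)\,|\xi\cdot e_i|^p, \tag{15}$$

where C is uniform for c_i in compact subsets of (0, β).

Fix i and omit it. Define

$$\zeta_j=(1-\sqrt h)(s-c)\,Q_je,\qquad\tau_0=ce,\qquad\tau_j=\tau_{j-1}+\vartheta\zeta_j .$$

For real t,

$$|ce+tQ_je|^2=yc^2+(1-y)(c+t)^2,$$

and this equals s²ω at t = s − c. Since y < 1, we get |ce + ζ_j| ≤ s√ω − √h/C. Also |τ_{j−1} − ce| ≤ Ch. For small h it follows that |τ_{j−1} + ζ_j| ≤ s√ω.

The tangent-line inequality for βt^p at t = √ω now gives

$$\beta|\xi|^p\ge p(\tau_{j-1}+\zeta_j)\cdot\xi-(p-1)s\omega .$$

Similarly, Φ(ξ) ≥ pτ_0·ξ − (p−1)c.

Apply (R) at each lamination. After the j-th lamination the slope is pτ_j. At the end we obtain

$$\Phi^+(\xi)\ge p\big[c+h(1-\sqrt h)(s-c)(1-y)\big]\,\xi\cdot e-(p-1)\big[c+h(s\omega-c)\big]-Ch^2 .$$

We have sω − c = (s−c)(1−y) − cy(1−r). So (9) can be rewritten as

$$K=p(s-c)(1-y)-(p-1)(s\omega-c).$$

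This proves (15) when ξ·e = 1. Homogeneity and evenness give it for all ξ.

**Iteration.** Start from (1, α|·|^p), with c_i = α. Take N steps of size h = N⁻¹log(1/f), following the control in the variable log v.

The fraction of the phase α tends to f. The constants in (15) follow Euler's scheme for (2), with an error O(h^{3/2}) per step. Since K is Lipschitz in c, they converge to c_i^y(1). Any limit point of the resulting energies proves (b).

Applying (b) to y_i = k/d shows that the bound of §4.3 is attained. This proves (c). ∎

### 5.3 Proof of Theorem 2

**Lemma 10.** Let p = 1 and φ ∈ 𝒢(f). Every norm ψ with α|·| ≤ ψ ≤ φ belongs to 𝒢(f).

*Proof.* Let ϑ_1 → 0 in Lemma 9 and use homogeneity. This shows that if φ_2 ∈ 𝒢(f_2), and φ_1 is attainable at any fraction, then 𝒢(f_2) contains

$$(\varphi_1\,\square_n\,\varphi_2)(\xi)=\min_{\zeta\in V_n}\{\varphi_1(\zeta)+\varphi_2(\xi-\zeta)\}.$$

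Write 𝒲(φ) = {τ : τ·ξ ≤ φ(ξ) for all ξ} for the dual ball. Then

$$\mathcal W(\varphi_1\,\square_n\,\varphi_2)\supset\mathcal W(\varphi_2)\cap\big(\mathcal W(\varphi_1)+V_n^\perp\big). \tag{16}$$

Fix a unit vector e and put c = ψ(e). Laminate the two pure phases, using a normal n with e ⊥ V_n and fractions that give the mean coefficient c. The result φ⁰ satisfies φ⁰(e) ≤ c. By (R), ±ce ∈ 𝒲(φ⁰).

Choose normals n_1, …, n_k such that the orthogonal complements of the spaces V_{n_j} form an orthogonal decomposition of e^⊥. In case (S), take n_1 = e. In case (L), take an orthonormal basis of e^⊥. Put

$$\varphi^j=\varphi^{j-1}\,\square_{n_j}\,\beta|\cdot| .$$

Since e ∈ V_{n_j} for each j, we have φ^k(e) ≤ c.

Let τ satisfy |τ| ≤ β and |τ·e| ≤ c. Start from (τ·e)e ∈ 𝒲(φ⁰), and add the other orthogonal components of τ one at a time. Every partial sum has norm at most β, so (16) gives τ ∈ 𝒲(φ^k). In particular 𝒲(ψ) ⊂ 𝒲(φ^k), that is, φ^k ≥ ψ.

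The norm φ^k □_{n_1} φ therefore belongs to 𝒢(f), lies between ψ and φ, and equals ψ at e. Repeat this operation along a dense sequence of directions e. The resulting norms decrease to ψ. ∎

The inclusion "⊂" in Theorem 2 follows from Theorem 1(a) and the bound φ ≥ α|·|.

Conversely, let α ≤ b_i ≤ c_i^y(1) for all i. The norm

$$\psi(\xi)=\max\{\alpha|\xi|,\ b_1|\xi\cdot e_1|,\ \dots,\ b_d|\xi\cdot e_d|\}$$

lies below the norm given by Theorem 1(b). By Lemma 10 it belongs to 𝒢(f), and ψ(e_i) = b_i.

Finally, differentiation gives

$$\frac{d}{dc}\log\Theta(c/\beta)=-\frac1{K(c,k/d)}<0 .$$

Thus vΘ(c(v)/β) is constant along (2) when y_i = k/d. Comparing v = f with v = 1 gives the equation for c_*. ∎

**Remark (exponents above 2).** Let 1 < p < 2, and let Ψ_A(t) be the infimum of ∫a^{1−p′}|τ|^{p′} over τ ∈ 𝓔^⊥ with mean t. By Fenchel duality, Ψ_A^{1/p′} and Φ_A^{1/p} are dual norms. For every limit Ψ of such energies at fraction f, Theorem 1(a) therefore gives a control with Ψ(e_i) ≥ c_i^y(1)^{1−p′} for all i. Theorem 1(b) gives, for every control, a limit satisfying the reverse inequalities. So we also obtain the optimal joint lower bounds for every exponent p′ > 2.
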